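# Four-colorings of the square lattice: spatial mixing, near-linear sampling, and rapid mixing of Glauber dynamics

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *coloring* is a proper vertex coloring with colors $\{0,1,2,3\}$. For a finite graph $G=(V,E)$, let $\mu_G$ be the uniform law on its colorings and $Z(G)$ their number. *Glauber dynamics* picks a vertex and a color uniformly, and recolors the vertex if the result is proper.

**Previous results.** On rectangles in $\mathbb Z^2$ with free boundary, Glauber dynamics with $q$ colors mixes in polynomial time for $q=3$ [GMP], for $q\ge6$ [AMMV, GJMP], and, by recent work of Platnick and Randall [PR], for $q=5$.

For $q=4$ the best known result is the main theorem of [PR]. It reduces the problem to a six-vertex model and applies the algorithm of Chen and Liu [CL]. On an $n$-vertex bipartite planar graph, this gives a randomized approximation of $Z(G)$ with relative error $\delta$ in $O(n^{13}\delta^{-2}\log^2(2n/\delta))$ operations, and hence a polynomial-time sampler. Rapid mixing of Glauber dynamics for four colors is left open in [PR]. To my knowledge, uniqueness of the Gibbs measure for four-colorings of $\mathbb Z^2$ was also open. It is the first planar case of a question in [ABCMS, §5.1], since uniqueness fails for $q\le3$.

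**New results.** Below, $C,c>0$ denote constants that may change from line to line, and $d$ is the distance in $\mathbb Z^2$.

**Theorem 1 (spatial mixing).** For every finite subgraph $G$ of $\mathbb Z^2$, all $P,T\subseteq V$, and every coloring $\xi$ of $P$ of positive probability,
$$\|\mu_G(X_T\in\cdot\mid X_P=\xi)-\mu_G(X_T\in\cdot)\|_{TV}\le C\sum_{t\in T}e^{-c\,d(t,P)} .$$
In particular, four-colorings of $\mathbb Z^2$ have a unique Gibbs measure.

**Theorem 2 (algorithms).** Let $G$ be any $n$-vertex subgraph of $\mathbb Z^2$, given with its coordinates.

1. A heat-bath dynamics with blocks of constant size mixes in $O(n\log(n/\varepsilon))$ steps.
2. A randomized algorithm approximates $Z(G)$ to relative error $\delta$, with probability at least $3/4$, in time $n^2\delta^{-2}\,\mathrm{polylog}(n/\delta)$.
3. A deterministic algorithm does so in time $(n/\delta)^{O(1)}$.

**Theorem 3 (Glauber dynamics).** On a rectangle with $n$ vertices, shorter side $s$ and free boundary, the inverse spectral gap of Glauber dynamics for four-colorings satisfies
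$$c\,ns^2\le t_{\rm rel}\le C\,ns^2\log^2(2s).$$
Hence $t_{\rm mix}(\varepsilon)=O\big(ns^2\log^2(2s)\,(n+\log(1/\varepsilon))\big)$.

Thus on all grid regions, with or without holes, sampling takes near-linear time, the counting exponent drops from 13 to 2, and counting can be derandomized. Theorem 3 settles the last open number of colors on rectangles, with a gap estimate that is tight up to logarithms. The constants are absolute but not explicit, and no computer assistance is used. For bipartite planar graphs that are not subgraphs of $\mathbb Z^2$, we do not improve on [PR].

**Method and credit.** We couple the hue pattern of a coloring, as used in [PR], to a random subgraph weighted by the size of the kernel of its Laplacian modulo 2. This is in the spirit of the Edwards–Sokal coupling and of Ge and Štefankovič's rank-weighted subgraphs. The key observation is that this subgraph is *strictly* dominated by the *critical* random-cluster model with cluster weight 4, and so is subcritical.

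We also adapt several established ideas:

- strict comparison (Aizenman–Grimmett; Bezuidenhout–Grimmett–Kesten) and disagreement percolation (van den Berg–Maes);
- the passage from weak to strong mixing in the plane [MOS];
- the degree of a four-coloring (Fisk; Mohar–Salas [MS]);
- droplet growth (Aizenman–Lebowitz) and constrained Poincaré inequalities [MT].

All the versions we need are proved here. Apart from textbook facts, the only external input is (RC) below.

## 2. Preliminaries

We write $B(z,r)$ and $S(z,r)$ for balls and spheres in the $\ell^1$ metric. Spheres are independent sets. The *height* of $(x,y)$ is $x+y$, and a vertex is even or odd according to its height. A *unit square* is a 4-cycle of $\mathbb Z^2$.

**Lemma 4 (repair).** Suppose every component of a finite set $U\subset\mathbb Z^2$ contains a unit square. Then every assignment of colors outside $U$ extends to $U$ with no monochromatic edge meeting $U$.

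*Proof.* This is the degree-choosability argument of Borodin and Erdős–Rubin–Taylor. In each component, color the vertices off the square greedily, in order of decreasing distance within $U$ from the square. Each has an uncolored neighbor at its turn. Every vertex of the square then has at least two available colors, and a 4-cycle is 2-choosable. ∎

Suppose every coloring in a family $\mathcal A$ can be turned into one in $\mathcal B$ by changing a fixed set of $m$ vertices. Then $|\mathcal B|\ge4^{-m}|\mathcal A|$. We apply this by prescribing colors on a set and repairing around it, giving arbitrary colors to vertices missing from $G$. We call this *finite energy*.

**Sparse sets.** A random subset $\mathfrak B$ of a square grid is *$\varepsilon$-sparse* if $\mathbb P(T\subseteq\mathfrak B)\le\varepsilon^{|T|}$ for all finite $T$. We say *sparse* if $\varepsilon\to0$ as a scale parameter grows, uniformly in all other data.

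It suffices to check sparseness for sets $T$ whose points are at least a fixed number of grid steps apart. The union of two sparse sets is sparse, and so is the set of points within a fixed number of steps of a sparse set. There are at most $C^m$ connected $m$-sets containing a given point, even with diagonal adjacency.

At scale $L$, *assign* to each vertex a point of $L\mathbb Z^2$ by rounding its coordinates. This point is within distance $L$ of the vertex, and connected sets are mapped to connected sets. For an edge set $F$, call $z\in L\mathbb Z^2$ *$F$-bad* if an $F$-path joins $S(z,L)$ to $S(z,2L)$. Let $C_F(U)$ be the union of the $F$-components meeting $U$.

**Random-cluster measures.** These always have cluster weight 4:
$$\phi(\omega)\propto4^{k(\omega)}\prod_{e\in\omega}\lambda_e,$$
where $k$ counts components and $\lambda_e>0$. They satisfy the FKG inequality, increase with the weights and the boundary wiring, and factorize over 2-connected components [Gr]. The critical weight on $\mathbb Z^2$ is 2 [BD]. By [DRT, Theorem 1.2]:

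> **(RC)** For constant weight $\lambda<2$, the wired measure on $B(0,r)$ connects $0$ to $S(0,r)$ with probability at most $e^{-c_\lambda r}$.

We write $\preceq$ for stochastic domination and use the block form of Holley's criterion. Partition the edges into groups, and let $\rho$ be a measure whose support is a subcube. Suppose that, for each group and each configuration off it, the conditional law of $\rho$ is dominated by that of a random-cluster measure $\phi$. Then $\rho\preceq\phi$. This remains true after conditioning the two measures on ordered configurations on a union of groups. To see this, couple the two group heat-bath chains monotonically.

## 3. A subcritical representation

### 3.1 The coupling

Identify the colors with $\mathbb F_2^2$ and write
$$X(v)=(\sigma(v)+\pi(v),\ \tau(v)+\pi(v)),$$
where $\pi$ is parity. Then $X$ is proper exactly when no edge has both $\sigma$ and $\tau$ differing at its ends.

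Let $D$ be the set of edges on which $\sigma$ differs. Equivalently, their ends have the same *hue*, the first coordinate of $X$. Call the components of $(V,D)$ *chains*. Properness says that $\tau$ is constant on chains.

Given $X\sim\mu_G$, choose $A\subseteq E$ uniformly among the sets for which $A\cap D$ has all degrees even. This condition says $\Delta_A\sigma=0$, where $\Delta_A$ is the Laplacian of $(V,A)$ modulo 2. Given $\sigma$, there are $2^{k(D)}$ choices of $\tau$ and $2^{|E|-|V|+k(D)}$ choices of $A$. So $(\sigma,A)$ is uniform among the solutions of $\Delta_A\sigma=0$. We record three consequences.

**(R1)** Given $X$, edges outside $D$ belong to $A$ independently with probability $1/2$, and $A\cap D$ is chosen independently in each chain. Given $(\sigma,A)$, the values of $\tau$ on the chains are independent and uniform.

**(R2)** The law of $A$ is $\nu_G(A)\propto|\ker\Delta_A|$, and given $A$, the vector $\sigma$ is uniform in the kernel. Condition on no $A$-edge leaving a set $W$, and on $(\sigma,A)$ inside $W$. Then the rest of $(\sigma,A)$ has the corresponding law for $G-W$.

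**(R3)** By the symmetry between $\sigma$ and $\tau$,
$$\mathbb P(x\overset D\leftrightarrow y)=\mathbb E(-1)^{\tau(x)+\tau(y)}=\mathbb E(-1)^{\sigma(x)+\sigma(y)}\le\mathbb P(x\overset A\leftrightarrow y).$$

Regard $\nu_G$ as a measure on the edge sets of a very large box. Its density with respect to the random-cluster measure of weight 2 is proportional to
$$h(A)=\mathbf 1_{A\subseteq E}\,\frac{|\ker\Delta_A|}{2^{|A|}4^{k(A)}}.$$

Adding an edge $uv$ adds $bb^T$ to $\Delta_A$, where $b=\mathbf 1_u+\mathbf 1_v$. This at most doubles the kernel. If some $x\in\ker\Delta_A$ has $x_u\ne x_v$, it halves the kernel: multiplying $(\Delta_A+bb^T)y=0$ by $x^T$ gives $b^Ty=0$. When $u$ and $v$ lie in different components, the indicator of either component is such an $x$. Therefore **$h$ is nonincreasing**.

The decrease can be strict. Take a unit square $v_1v_2v_3v_4$ with pendant edges $v_1u_1$ and $v_2u_2$, where $u_1,u_2$ are adjacent in $\mathbb Z^2$. The indicator of $\{v_1,v_3,u_1\}$ is in the kernel. So adding $u_1u_2$, which completes a *domino*, divides $h$ by 4.

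### 3.2 Strict domination

A *cell* is the graph induced by a translate of $\{-2,\dots,2\}^2$ without its four corners. Its *core* $J$ consists of the edges meeting the central $3\times3$ square. Each of the twelve boundary vertices has one edge in $J$, its *spoke*.

For any wiring of the boundary vertices, $J$ lies in one 2-connected component. Indeed, the central square is 2-connected, and every spoke lies on a cycle through a central edge. *Standard* cells are those centered on $5\mathbb Z^2$. They are vertex-disjoint.

**Lemma 5.** Let $\phi$ be a random-cluster measure on a cell, with any boundary wiring. Let $h\ge0$ be nonincreasing and depend on some edge $f\in J$. Then $h\phi/\phi(h)\preceq\phi'$ for every $\phi'$ obtained from $\phi$ by a sufficiently small change of the weights in $J$.

*Proof.* For increasing $F$ put $I_e(F)=\phi(F\mid e\text{ open})-\phi(F\mid e\text{ closed})$. This is positive if $F$ depends on $e$. Conditioning on $e$ and applying FKG gives, for increasing $F,F'$,
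$$\operatorname{Cov}(F,F')\ge\operatorname{Var}(\omega_e)\,I_e(F)\,I_e(F').\tag{1}$$

We also have $I_f(F)>0$ if $F$ does not depend on $f$ but depends on an edge $e$ sharing a cycle with $f$. Indeed, on the other edges, $\phi(\cdot\mid f\text{ open})$ is $\phi(\cdot\mid f\text{ closed})$ reweighted by $1+3\cdot\mathbf 1\{\text{the ends of }f\text{ are connected}\}$. This function is increasing and depends on $e$, so we may apply (1) to $\phi(\cdot\mid f\text{ closed})$.

Now let $U$ be an increasing event. If $U$ depends on an edge of the 2-connected component containing $J$, then (1) at $f$ gives $\phi(h\mathbf 1_U)/\phi(h)<\phi(U)$. This inequality survives a small perturbation of its right side. Otherwise $\phi'(U)=\phi(U)$ by factorization, and FKG suffices. There are finitely many events $U$. ∎

Let $\phi^e$ have weight $2\theta_1$ on a spoke $e$ and weight 2 on the rest of the cell. Let $\phi^J$ have weight $2\theta$ on $J$ and weight 2 on the rest.

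**Lemma 6.** There are absolute $\theta_1,\theta\in(0,1)$ such that, for every $G$, cell and spoke $e$,
$$\nu_G(\cdot\mid A\text{ off the cell})\preceq\phi^e\preceq\phi^J,$$
where the wiring is induced by $A$ off the cell.

*Proof.* On the cell, the function $h$ of §3.1 depends on an edge of $J$. Either an edge of $J$ is missing from $G$, or we can place an isolated domino in the central square. Up to a scalar there are finitely many possible restrictions of $h$, and there are finitely many wirings. So Lemma 5 gives $\theta_1$. Applying it again with $h=\theta_1^{\omega_e}$ gives $\theta$. ∎

**Lemma 7.** There is $\lambda<2$ with the following property. Let $\phi$ have weights at most 2, and at most $2\theta$ on the cores of all standard cells contained in a set $U$. Then $\phi$ is dominated by the measure with weight $\lambda$ on the edges at distance more than $C$ from $U^c$, and weight 2 elsewhere.

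*Proof.* Run through the 25 translates of the family of standard cells by unit shifts. Suppose the current dominating measure has weight $2\theta'<2$ on a set $E'$ and weight 2 elsewhere, where $E'$ contains the cores of the previous family.

Away from $U^c$, each core $J$ of the next family meets $E'$. Apply Lemma 5 in its cell, with weight 2 on $J$ and $h=(\theta')^{|\omega\cap J\cap E'|}$. By Holley's criterion we may add all these cores to $E'$, at the price of replacing $\theta'$ by a larger constant below 1. Each round loses a bounded layer next to $U^c$. Every edge belongs to a core in one of the 25 families. ∎

By Lemmas 6 and 7, $\nu_G$ is dominated by a measure of weight $\lambda<2$ on an arbitrarily large neighborhood of $G$. By (RC) and (R3), the $A$-bad points are sparse, and
$$\mathbb P(x\overset D\leftrightarrow y)\le Ce^{-c\,d(x,y)}.\tag{2}$$

Small components alone do not imply mixing, since $\nu_G$ is not monotone. We also need a coupling.

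**Lemma 8.** Let $U\subseteq V$. The vectors $\sigma$ for $G$ and for $G-U$ can be coupled to agree outside a random set $W\supseteq U$ satisfying $\mathbb P(t\in W)\le Ce^{-c\,d(t,U)}$ for all $t$.

*Proof.* We reveal $A\sim\nu_G$, $A'\sim\nu_{G-U}$ and a set $\omega\supseteq A\cup A'$ one edge at a time. Let $W$ be the set currently joined to $U$ in $\omega$. A standard cell is *fresh* if it misses $U$ and none of its edges has been revealed. At time $j$, let $\phi_j$ have weight $2\theta$ on the fresh cores and weight 2 elsewhere, conditioned on the revealed part of $\omega$.

Take an unrevealed edge $e$ at a vertex $v\in W$. If $e$ is not in a fresh cell, put $\psi=\phi_j$. Otherwise $v$ is a boundary vertex of that cell. In this case replace $e$ by the spoke at $v$, and obtain $\psi$ from $\phi_j$ by using the weights of $\phi^e$ in this cell.

Apply Holley's criterion with the fresh cells and the remaining single edges as groups. By Lemma 6 and the monotonicity of $h$, both conditional laws of $A,A'$ are dominated by $\psi$, and $\psi\preceq\phi_j$. So we can reveal $A_e,A'_e\le\omega_e$, with $\omega_e$ drawn from $\psi$.

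Since $\phi_{j+1}=\psi(\cdot\mid\omega_e)$, the process $\phi_j(t\leftrightarrow U)$ is a supermartingale. Stop when all edges meeting $W$ are revealed. By Lemma 7 and (RC),
$$\mathbb P(t\in W)\le\phi_0(t\leftrightarrow U)\le Ce^{-c\,d(t,U)}.$$
No edge of $A$ or $A'$ leaves $W$. By (R2), both samples can be completed identically outside $W$. ∎

**Lemma 9.** For $F\in\{A,D\}$ and $U\subseteq V$, we have $\mathbb P(|C_F(U)|\ge m)\le e^{C|U|-cm}$.

*Proof.* We first show that the $D$-bad points are sparse. It suffices to treat those with no $A$-bad point within distance $3L$. For such a point $z$, the set $C_A(B(z,2L))$ lies in $B(z,5L)$.

Given points more than $12L$ apart, reveal $(\sigma,A)$ on these sets in turn, stopping if one leaves its ball of radius $5L$. At each turn, (R2) shows that the unrevealed part is the same model on a subgraph containing $G[B(z,2L)]$. By (2), $z$ is $D$-bad with conditional probability at most $CL^2e^{-cL}$. This proves sparseness.

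Fix a large $L$ and consider the set of grid points assigned to $C_F(U)$. Each of its components contains a point assigned to $U$, so there are at most $C^{j+|U|}$ possibilities of size $j$. Each of its points is $F$-bad or within distance $2L$ of $U$. The required probability is therefore at most
$$\sum_{j\ge m/L^2}C^{j+|U|}\,2^j\,\varepsilon^{\,j-25|U|},$$
where $\varepsilon$ is as small as we wish. ∎

## 4. Arbitrary boundary conditions

A boundary condition at scale $L$ costs a factor $e^{O(L)}$, so by Lemma 9 it can force only components of volume $O(L)$. Such components are thin in many places, and we show that they die out.

**Proposition 10.** As $L\to\infty$, the following events have probability $o(1)$ conditional on the colors outside $B(z,6L)$, uniformly in $G$, $z$ and these colors.

(a) $z$ is $D$-bad.

(b) $z$ is $A$-bad, and no grid point within distance $3L$ of $z$ is $D$-bad.

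*Proof.* Write $B_r,S_r$ for the balls and spheres about $z$. On event (b), every chain meeting $B_{2L}$ lies in $B_{5L-1}$. By (R1) and the Markov property, we may therefore replace $G$ by $G[B_{6L+1}]$ in both parts.

Repairing in $B_{6L}\setminus B_{6L-3}$ shows that the boundary condition on $S_{6L+1}$ has probability at least $e^{-CL}$. By Lemma 9 there is $C_1$ such that, with conditional probability $1-o(1)$,
$$|C_D(S_L)|\le C_1L,\qquad |C_A(S_L)|\le C_1L.\tag{3}$$

We use the following elementary fact. If each trial in an adaptively chosen sequence succeeds with conditional probability at least $p$, then the probability of making at least $m$ trials with no success is at most $(1-p)^m$.

*(a)* Fix a hue. For $L\le r\le 2L$, let $T_r$ be the set of vertices of $S_r$ joined to $S_L$ inside $B_r$ by a path of this hue.

Condition on the colors in $B_r$. Each $G$-neighbor of $T_r$ in $S_{r+1}$ has at most two neighbors in $S_r$, and one of them has the fixed hue. So it can be given a color of the other hue, and we can repair using unit squares outside $B_{r+1}$. Thus $T_{r+1}=\emptyset$ with conditional probability at least $c^{|T_r|}$.

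Make a trial whenever $|T_r|\le2C_1$. On (3), at least $L/2$ trials are made. If $z$ is $D$-bad, then for one of the two hues they all fail. This proves (a).

*(b)* Let $W$ be the set joined to $S_L$ by $A$-paths inside $B_{2L}$. On (3), the connected set $W\cup S_L\cup S_{L+1}$ is covered by a walk of length $O(L)$. At a smaller scale $\ell$, it is therefore assigned a connected set of at most $C_2L/\ell$ grid points, with $C_2$ independent of $\ell$.

By (a), the $D$-bad points of scale $\ell$ in $B_{3L}$ are sparse under our conditional law. Fix $\ell$ large. A union bound over connected sets shows that, with probability $1-o(1)$, at most $L/(20\ell)$ of the assigned points are $D$-bad. The vertices assigned to these bad points lie on at most $3L/20$ spheres. Every other vertex of $W$ has a chain of size at most $|B(0,2\ell)|$. Moreover, at most $L/4$ spheres contain more than $4C_1$ vertices of $W$.

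Put $K=4C_1|B(0,2\ell)|$. With probability $1-o(1)$, at least $L/2$ radii $r\in[L,2L)$ satisfy:
$$\text{the chains meeting }W\cap S_{r+1}\text{ have at most }K\text{ vertices in total.}\tag{4}$$

Now condition on $X$ and on $A\cap D$. The other edges are independent fair coins. Let $W_r$ be the set joined to $S_L$, inside $B_{2L}$, by those edges of $A$ that lie in $D$ or inside $B_{r+1}$. Put $T'_r=W_r\setminus B_r$.

A path from $S_L$ to a vertex of $T_r'$ of this kind uses only $D$-edges after its last visit to $S_{r+1}$. So (4) implies $|T'_r|\le K$. That inequality in turn implies $T'_r\subseteq B_{r+K}$.

When $|T'_r|\le K$ and $r+K<2L$, make a trial. It succeeds if no edge of $A\setminus D$ meets $T'_r$, apart from edges inside $B_{r+1}$. Success gives $W=W_r$, so $z$ is not $A$-bad. Given the edges inside $B_{r+1}$, success has probability at least $2^{-4K}$, and it is determined by the edges inside $B_{r+K+1}$.

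Hence the trials in each residue class modulo $K$ form an adaptive sequence. By (4), some class contains at least $L/(2K)-1$ trials. This proves (b). ∎

**Proof of Theorem 1.** Condition on $X_P=\xi$, and consider grid points at distance more than $6L$ from $P$. The $D$-bad ones are sparse by (a). Given $X$, the events (b) at well-separated points are independent, and each has a probability determined by $X$ on $B(z,5L)$. So these points are sparse too. Consequently, the $A$-bad and $D$-bad points at distance more than $10L$ from $P$ are sparse. Fix $L$ large.

Let $N$ consist of $C_D(P)$ and its $G$-neighbors, and put $U=C_A(N)$. Let $t\in T$, and assume that $r=d(t,P)$ is large, since otherwise there is nothing to prove.

If $U$ meets $B(t,2r/3)$, then $B(t,5r/6)$ contains an $A$-path or a $D$-path of diameter at least $r/20$. The grid points assigned to this path form a connected set of at least $cr$ bad points. Hence
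$$\mathbb P\big(U\cap B(t,2r/3)\ne\emptyset\mid X_P=\xi\big)\le Ce^{-cr}.\tag{5}$$

The event $\{U=U_0\}$ is determined by $\sigma$ on $U_0$ and by $A$ on the edges meeting $U_0$. By (R1), these data also determine $\mathbb P(X_P=\xi\mid\sigma,A)$. So by (R2), given these data and $X_P=\xi$, the vector $\sigma$ outside $U$ has the unconditioned law for $G-U$.

Use Lemma 8 to couple it with an unconditioned sample $\sigma^*$ for $G$. By (5), Lemma 8 and (2), the following both hold except with probability $Ce^{-cr}$:

- the two vectors agree on $B(t,r/3)$;
- the $\sigma^*$-chain of $t$ lies in $B(t,r/3-1)$.

If this holds for all $t\in T$, then the chains meeting $T$ coincide in the two samples and avoid $P$. Give them the same values of $\tau$. The colorings then agree on $T$.

Uniqueness follows by taking $G=B(0,r)$ and $P=S(0,r)$, with $r\to\infty$. ∎

## 5. Sampling and counting

Order $\mathbb Z^2$ by decreasing height, breaking ties by the first coordinate. A *stepped half-plane* is the set of vertices after a given vertex in this order.

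**Lemma 11.** Let $\Omega$ be a sufficiently large ball or a stepped half-plane. Take two color assignments on $V\setminus\Omega$ that differ only at $y$. For each, consider the uniform extension to $V\cap\Omega$ that is proper on all edges meeting $\Omega$. The two laws outside $B(y,r)$ are at total variation distance at most $\eta(r):=Ce^{-c\sqrt r}$.

*Proof.* Delete the edges inside $V\setminus\Omega$, so that Theorem 1 applies. Use the coordinates $x_1+x_2$ and $x_1-x_2$. Spheres become axis-parallel squares, and the boundary of $\Omega$ lies along at most four axis-parallel lines.

Let $g=\lfloor\sqrt r\rfloor$ be large. For all but boundedly many $\rho\in\{2g,4g,\dots\}\cap[0,r]$, each side of $S=S(y,\rho)$ is at distance at least $g$ from those lines that are parallel to it. Such a sphere crosses the boundary of $\Omega$ at most eight times, always perpendicularly and far from all corners.

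Fix such a $\rho$, and condition the two samples arbitrarily on $B(y,\rho-g)$. Let $T$ consist of the vertices of $S\cap V$ at distance at least $d_0$ from $\Omega^c$. By Theorem 1, the two laws on $T$ differ by at most $Ce^{-cd_0}+Cre^{-cg}\le1/2$, for a large constant $d_0$. Couple the samples $X,Y$ accordingly.

When $X_T=Y_T$, change $X$ to equal $Y$ on the boundedly many remaining vertices of $S\cap\Omega$. These colors are compatible with their common neighbors outside $\Omega$. Near each crossing, $\Omega\setminus S$ consists of two quadrants. Every vertex of such a quadrant is in, or adjacent to, a unit square in that quadrant. So we can repair $X$ in a fixed bounded subset of $\Omega\setminus S$.

By finite energy, both laws give each coloring $\zeta$ of $S\cap V$ probability at least $c\,\mathbb P(X_T=Y_T,\ Y_S=\zeta)$. They can therefore be coupled to agree on $S$, and hence everywhere outside it, with probability at least $c/2$. Make these attempts successively from the inside out. There are at least $c\sqrt r$ of them. ∎

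**Proof of Theorem 2.** (1) Fix a large constant $L$. The chain chooses $z$ uniformly among the points with $d(z,V)\le L$ and resamples $V\cap B(z,L)$. By Lemma 4, the update also makes sense on improper assignments.

Consider two assignments that differ at one vertex $y$. At least $2L^2$ choices of $z$ remove the disagreement. At most $4(L+1)$ choices create new ones. By Lemma 11, each of these creates in expectation at most
$$CL^{2/3}+CL^2\eta(L^{1/3})=o(L).$$
There are $O(n)$ choices in all, so the expected Hamming distance contracts by $1-c/n$. Path coupling (Bubley–Dyer) gives the claim.

(2, 3) Let $G_i$ be induced by the first $i$ vertices $v_1,\dots,v_i$. The ratio $Z(G_i)/Z(G_{i-1})$ is the $\mu_{G_{i-1}}$-expectation of the number of colors available at $v_i$. It is at least $4^{-3}$, by repairing a unit square containing $v_i$.

By Theorem 1, replacing $G_{i-1}$ by its restriction to $B(v_i,r)$, with $r=O(\log(2n/\delta))$, changes this ratio by a relative error of at most $\delta/(10n)$. A transfer matrix computes the local expectation exactly in time $e^{O(r)}$. This proves (3).

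Alternatively, estimate each local expectation from $Cn/\delta^2$ independent samples. By (1), a sample with total variation error $c\delta/n$ costs $\mathrm{polylog}(n/\delta)$. The product of the estimates has relative variance at most $\delta^2/100$ for large $C$. Chebyshev's inequality proves (2). ∎

## 6. What single-site moves can do

This section is deterministic and concerns colorings of all of $\mathbb Z^2$. A *move* is a legal recoloring of one vertex.

The *pattern* of a coloring is its restriction to the even vertices. An assignment to the even vertices is a pattern exactly when each odd vertex sees at most three colors. Two patterns that differ in finitely many places are related by a *step* if each odd vertex sees at most three colors in both patterns together.

A step can be performed by moves at the changed vertices and their neighbors: first give each such odd neighbor a color missing from both patterns. Conversely, every move is a step. We may therefore work with patterns.

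A set is *flat* if all its even vertices have color 0. A *stopper* is an odd vertex whose four neighbors have color 0.

### 6.1 Charge and particles

Let $[a,b,c]$ be the sign of $(a,b,c)$ if it is a permutation of $(1,2,3)$, and zero otherwise. If $a,b,c,d$ are not all distinct, then
$$[b,c,d]-[a,c,d]+[a,b,d]-[a,b,c]=0.\tag{6}$$

If an odd vertex $v$ sees colors $n_1,\dots,n_4$ counterclockwise, its *charge* is
$$q_v=[n_1,n_2,n_3]+[n_1,n_3,n_4]\in\{0,\pm1\}.$$
By (6), this does not depend on which neighbor comes first.

If a move changes $n_1$ from $a$ to $b$, then by (6) the charge $q_v$ changes by $[a,b,n_2]-[a,b,n_4]$. These terms cancel around the recolored vertex. So **moves conserve total charge**. We compare total charges only for colorings that differ in finitely many places.

A *particle* is an odd vertex that sees $(1,1,2,3)$ or $(1,1,3,2)$ in otherwise flat surroundings. Its charge is $+1$ or $-1$. A pattern is *finite* if it has finitely many nonzero entries.

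**Lemma 12.** A finite pattern can be translated by $(\pm1,\pm1)$ through steps that change only its old and new supports. A finite pattern of total charge zero can be erased by finitely many steps.

*Proof.* View the even vertices as a square lattice whose faces are the odd vertices. If three consecutive columns take at most two distinct values, then overwriting the middle one by either neighbor is a step. The same holds for rows. Shifting columns one at a time, we can therefore translate the pattern, or duplicate any column or row.

Duplicate all rows and columns many times, so that the faces seeing $\{1,2,3\}$ are far apart. Setting all vertices outside these faces to 0 is a step. Only isolated faces remain. Let $a,b,c$ denote distinct nonzero colors.

A face $(a,b,c,b)$ can be changed to $(b,b,c,b)$ and then erased. A face $(a,a,b,c)$ can be changed to $(a,b,b,c)$. Repeating this operation advances both the position and the color of the repeated entry, so it visits all twelve faces of the same charge.

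Two faces of opposite charge can thus be made mirror images and placed side by side, with columns $0,C,C',0,C',C,0$. The column rule erases these from the middle outward. ∎

The same operations apply to a finite pattern placed inside a sufficiently large flat region.

**Lemma 13 (flattening).** For even $z$, any coloring can be changed inside $B(z,3)$ so that $z$ gets color 0 and every even vertex of color 0 keeps that color.

*Proof.* Recolor from the outside in. Give each vertex of $S(z,3)$ a nonzero color absent from its outer neighbors, if there is one. This can fail only at one of the four tips, which must then have had color 0 already and keeps it.

Give $S(z,2)$ color 0, except for the tips adjacent to such a failed tip. These were nonzero before, and each has three outer neighbors, so it has an available color. Each vertex of $S(z,1)$ now sees at most one nonzero outer color. Give it another nonzero color, and give $z$ color 0. ∎

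Flattening is an edit of the coloring, not a sequence of moves. Our next aim is to realize such edits by moves.

### 6.2 Editing next to a flat region

Let the *hole* $H$ be a half-plane $\{x+y<m\}$ or a quadrant $\{x<m,\ y<m\}$. Its boundary path $\Gamma$ consists of the vertices of heights $m$ and $m+1$ in the first case, and of $\{x,y\le m\}\setminus H$ in the second. Every vertex of $H$ is uniquely $p-j(1,1)$ with $p\in\Gamma$ and $j\ge1$.

**Lemma 14 (a flat region simulates a hole).** Suppose that $T$ moves in the graph $\mathbb Z^2\setminus H$, all inside $B(0,r)$, lead from the restriction of $X$ to a coloring $Y$ of that graph. Suppose that $X$ is flat on $(H\cup\Gamma)\cap B(0,r+8T+10)$. Then steps lead from $X$ to a pattern that agrees with $Y$ outside $H$. They change only the moved vertices and vertices of $H\cap B(0,r+8T)$.

*Proof.* Let $\psi_0,\dots,\psi_T$ be the colorings of $\mathbb Z^2\setminus H$, and put $\psi_i=\psi_0$ for $i<0$. At time $t=0,\dots,4T$, use $\psi_{\lfloor t/4\rfloor}$ outside $H$. For even $p\in\Gamma\cap B(0,r)$ and $1\le j\le t$, give $p-j(1,1)$ the color $\psi_{\lfloor(t-j)/4\rfloor}(p)$. By flatness, this formula also describes the nearby unchanged even vertices of $H$.

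Consider an odd vertex $p-j(1,1)$ with $j\ge0$ next to a changed vertex. At times $t$ and $t+1$, each color it sees is the color of a neighbor of $p$ outside $H$, in some $\psi_{\lfloor t'/4\rfloor}$ with $t-j-1\le t'\le t-j+2$. At most two consecutive $\psi_i$ occur, so it sees at most three colors. Odd vertices outside $H\cup\Gamma$ have no neighbor in $H$ and likewise see only two consecutive $\psi_i$. So each increment of $t$ is a step. ∎

In $\mathbb Z^2\setminus H$ we use a recursive procedure $\mathrm{push}(v,\gamma)$. It requires that the north and east neighbors of $v$ do not have color $\gamma$.

1. For each west or south neighbor $u\notin H$ of color $\gamma$, choose a color $\gamma'\ne\gamma$ absent from the north and east neighbors of $u$, and call $\mathrm{push}(u,\gamma')$.
2. Give $v$ color $\gamma$.

The procedure changes only vertices that are coordinatewise at most $v$. So the two recursive calls do not undo one another, and the final move is legal.

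Let $Y$ differ from $X$ only in a finite set $\Theta$ disjoint from $H$. Suppose that no north or east neighbor of $\Theta$ outside $\Theta$ is coordinatewise below a vertex of $\Theta$. Call $\mathrm{push}(v,Y(v))$ for $v\in\Theta$ in order of decreasing height. Provided the calls terminate, they *install* $Y$ on $\Theta$, possibly changing other vertices to the southwest.

**Lemma 15 (editing).** For every $k$ there are $a\ge k$ and $b$ such that the following holds for all $g\ge2$, with $M=g^b$. Suppose that, within $B(0,M)$:

- $X$ is flat on $\{x,y\le-a\}$;
- every horizontal segment of $g$ vertices in $\{x<-a,\ |y|\le a\}$ contains a stopper;
- every vertical segment of $g$ vertices in $\{y<-a,\ |x|\le a\}$ contains a stopper.

If $Y$ differs from $X$ only in $B(0,k)$ and has the same total charge, then moves in $B(0,M)$ lead from $X$ to $Y$. The same holds about any center and for any of the four quadrants.

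*Proof.* **Step 1.** First suppose that $X$ is flat on the pocket
$$P=\{x+y\le-k-6\}\cap B(0,K),$$
where $K=K(k)$ is large. Take $H=\{x+y<-k-12\}$, and install $Y$ on the finite triangle $\Theta=\{x,y\le k\}\setminus H$. All calls stay in $\Theta$, and their number is bounded in terms of $k$.

Lemma 14 leads to the pattern of $Y$ together with a bounded finite pattern in $H$, surrounded by flat vertices. By conservation, this extra pattern has charge zero. Translate it deep into the pocket and erase it, using Lemma 12. Only finitely many extra patterns can arise, so a single $K$ suffices.

**Step 2.** We now create the pocket temporarily. Obtain $X^*$ from $X$ by flattening all even vertices of $P$. Put $a=K+5$ and $H=\{x,y<-a\}$, and install $X^*$ on
$$\Theta=\{x+y\le-k-3\}\cap[-K-3,K+3]^2.$$

We bound the number of calls. Those in $[-a,a]^2$ are generated only from that square, so their number is bounded. All other calls lie in the two arms named in the hypotheses, and neither arm calls the other.

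Consider row $y$ of the horizontal arm. Let $N$ bound the number of calls in the square and in the higher rows of this arm. The calls in row $y$ form at most $N$ successive leftward runs, each starting within $N$ columns of the square.

Consider the first original stopper in this row that is at least two columns to the left of all earlier runs and of all calls in higher rows. Its north and west neighbors still have color 0. If called, it receives a nonzero color and makes no call to the west. So each run extends the range reached by at most $g+2$ columns, and the row has at most $N^2(g+3)$ calls.

Induction over the $2a+1$ rows, and the same argument for columns, shows that the calls terminate after $g^{O_k(1)}$ moves. For large $b$, Lemma 14 now gives moves in $B(0,M)$ that make $P$ flat.

These moves have height at most $-k-2$, so they are not adjacent to $B(0,k)$. They can therefore be applied verbatim to $Y$. Step 1 connects the two resulting colorings. Finally, undo the moves applied to $Y$. ∎

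### 6.3 Growing a flat square

From now on squares are axis-parallel, and $\mathrm{top}(\Sigma)$ is the largest height in $\Sigma$. Fix a small absolute $\kappa>0$ so that, for large $\ell$, we can place $3\kappa\ell^2$ particles on a widely spaced grid in a square of side $\ell/2$. The spacing is chosen to let particles pass between one another and cancel, as in Lemma 12.

Given parameters $a$ and $\ell_0$, call a square $\Sigma$ of side $\ell$ *regular* if:

1. every horizontal or vertical segment of $\lceil\log^2\ell\rceil$ vertices lying within distance $2a$ of $\Sigma$ contains a stopper of height less than $\mathrm{top}(\Sigma)$;
2. the total charge in $\Sigma$ has absolute value at most $\kappa\ell^2$.

A square $\Lambda$ of side $L$ is *good* if there are regular squares
$$\Sigma_{\ell_0}\subset\Sigma_{\ell_0+1}\subset\dots\subset\Sigma_L=\Lambda,$$
with $\Sigma_\ell$ of side $\ell$, such that the *seed* $\Sigma_{\ell_0}$ is flat and lies in the concentric square of side $L/20$ in $\Lambda$.

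**Lemma 16.** For every $r_0$ there is $a$ such that the following holds for all large $\ell_0$. Let $\Lambda$ be good for $X$. Let $Y$ differ from $X$ only in $B(y,r)$, where $r\le r_0$ and
$$d(y,\Lambda)\le r+10<d(y,\Sigma_{\ell_0}).$$
Obtain $X^+$ from $X$ by adding particles of one sign, in a fixed arrangement at the center of the seed, so that $X^+$ and $Y$ have the same charge. Then moves within distance $L$ of $\Lambda$ connect $Y$ to $X^+$.

*Proof.* Let $\ell_1$ be the first index with $d(y,\Sigma_{\ell_1})\le r+10$. This distance is at least $r+9$. For $\ell=\ell_0,\dots,\ell_1-1$, flatten the even vertices of $\Sigma_{\ell+1}\setminus\Sigma_\ell$ one at a time. This gives colorings $X=X_0,X_1,\dots$. The edits avoid $B(y,r+1)$, so the same edits give colorings $Y=Y_0,Y_1,\dots$.

At stage $\ell$, both $X_t$ and $Y_t$ are flat on $\Sigma_\ell$ and retain all stoppers of $X$ outside $B(y,r+1)$. By regularity, their charges differ from that of $Y$ by at most
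$$\kappa\ell^2+C\ell+Cr_0^2\le2\kappa\ell^2.$$
Correct these differences by storing particles in the concentric square of side $\ell/2$ in $\Sigma_\ell$. By Lemma 12, stored particles can be rearranged, and opposite ones cancelled. The two corrected sequences begin at $X^+$ and at $Y$.

Consecutive corrected colorings are connected as follows. One flattening changes the charge by a bounded amount. Compensate for it with particles in $\Sigma_\ell$ at bounded distance from the edit. Apply Lemma 15 with $g=3\lceil\log^2\ell\rceil$ and with the quadrant pointing toward the center of $\Sigma_\ell$. For large $\ell_0$ we have $M\le\ell/10$, so the hypotheses hold and the store is untouched. Then carry the new particles to the store.

At the end, the two colorings differ only in $B(y,r)$ and in the store. One more compensated edit connects them. All these edits have radius bounded by some $k=k(r_0)$, which determines $a$ through Lemma 15. ∎

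## 7. Proof of Theorem 3

Let $G$ be the rectangle and $X\sim\mu_G$. Extend $X$ to a coloring $\widetilde X$ of $\mathbb Z^2$ as follows. An outside even vertex gets 0, or 1 if it is adjacent to a 0 in $G$. An outside odd vertex gets 2, or 3 if it is adjacent to a 2 in $G$. This is proper because each outside vertex has at most one neighbor in $G$. Regularity and goodness refer to $\widetilde X$.

We choose constants in the following order: a large radius $R$, then $r_0=CR$, then $a$, then $\ell_0$, and finally a large multiple $L$ of 20.

### 7.1 Good squares are likely

The *window* of a square $\Sigma$ consists of the vertices within distance $2a+20$ of $\Sigma$ that have height at most $\mathrm{top}(\Sigma)+2$. The colors of $X$ in the window determine whether $\Sigma$ is regular or good.

**Lemma 17.** For large fixed $\ell_0$, a square of side $L$ fails to be good with probability $O(L^{-p})$ for every $p$. This holds uniformly in the rectangle and conditionally on any colors outside the window.

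*Proof.* We first show that a square $\Sigma$ of side $\ell$ is regular, even with $\kappa/3$ in place of $\kappa$, except with probability
$$C\ell^2e^{-c\log^2\ell},\tag{7}$$
given any colors outside its window.

To make an odd vertex $v$ a stopper, prescribe color 0 on the even vertices and 1 on the odd vertices of $B(v,2)\cap V$, and repair in $B(v,5)\setminus B(v,2)$. This also works at or beyond the boundary of $G$. Each segment in condition 1 offers at least $c\log^2\ell$ disjoint such balls with centers of height at most $\mathrm{top}(\Sigma)-20$. Finite energy and a union bound give (7) for condition 1.

For condition 2, tile $\Sigma\cap V$ by squares of large constant side $m$, separated by grid lines, and condition on everything outside the tiles. The interior charges of the tiles are then independent. Exchanging colors 2 and 3 shows that each interior $q_v$ has unconditional mean zero. By Theorem 1, the conditional mean charge of a tile is therefore $O(m)$. All other vertices contribute $O(\ell^2/m+m\ell)$, since charges vanish at distance more than 2 from $G$. For large $m$, Hoeffding's inequality bounds the failure probability by $Ce^{-c\ell^2}$. This proves (7).

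In the central square of side $L/20$, choose $cL$ squares of side $\lfloor\sqrt L\rfloor$ with disjoint windows. We can arrange that each window is inside $G$ or at distance more than 2 from it. In each square, fix a nested sequence of squares down to side $\ell_0$.

For a window outside $G$, the whole sequence is flat and regular. For a window inside $G$, (7) shows that with conditional probability at least $1/2$ the whole sequence is regular with constant $\kappa/3$. Flatten its smallest square. This preserves stoppers, and changes the charge in each square by at most $\kappa\ell_0^2/3+C\ell_0$. By finite energy, the sequence is regular with a flat seed with conditional probability at least $c(\ell_0)>0$.

So one of these sequences succeeds, except with probability $e^{-cL}$. By (7), all subsquares of side at least $\lfloor\sqrt L\rfloor$ are regular, except with probability $L^{O(1)}e^{-c\log^2L}$. On both events, the successful sequence extends to side $L$. ∎

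### 7.2 A constrained Poincaré inequality

List $V$ as $v_1,\dots,v_n$ in the order of §5. Let $\mathcal F_i$ be generated by the first $i$ colors, and put
$$B_i=B(v_i,R)\cap\{v_i,\dots,v_n\}.$$

Fix $i$. Let $\Lambda_{0,0}$ be the square of side $L$ with northeast corner $v_i-(R+10,0)$. For integers $\alpha\ge0$ and $\beta$, put
$$\Lambda_{\alpha,\beta}=\Lambda_{0,0}+\tfrac L{10}(-\alpha+\beta,\,-\alpha-\beta).$$
All their windows come after $v_i$ in the order and avoid $B_i$. Call an index *bad* if its square is not good. By Lemma 17, given $\mathcal F_{i-1}$, the bad indices are $\varepsilon$-sparse, where $\varepsilon=O(L^{-p})$ for every $p$.

Let $w_m=\lceil\ln(m+2)\rceil$. Let $E_{i,m}$ be the event that $m\ge0$ is the least integer for which $(m,0)$ belongs to a connected set of $w_m$ bad indices, with diagonal adjacency allowed. This event is determined by colors within distance $CL(m+1)$ of $v_i$. Its conditional probability is at most $(C\varepsilon)^{w_m}$. Put
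$$\chi_i=1-\sum_{m\ge0}\mathbf 1_{E_{i,m}}.$$
None of these events depends on the colors in $B_i$.

**Lemma 18.** For large $R$, and then large $L$, every function $f$ satisfies
$$\operatorname{Var}f\le4\sum_i\mathbb E[\chi_i\operatorname{Var}_{B_i}f],$$
where $\operatorname{Var}_{B_i}$ is the variance conditional on the colors outside $B_i$.

*Proof.* Write $\nabla_jf=\mathbb E[f\mid\mathcal F_j]-\mathbb E[f\mid\mathcal F_{j-1}]$, so that $\operatorname{Var}f=\sum_j\|\nabla_jf\|_2^2$. Let $\mathbb E_i$ and $\|\cdot\|_{(i)}$ denote the expectation and the $L^2$ norm given $\mathcal F_{i-1}$.

Put $g=\nabla_if/\|\nabla_if\|_{(i)}$, or $g=0$ if the denominator vanishes. Every possible color of $v_i$ has conditional probability at least $c$, by repair in unit squares to its southwest. So $|g|\le C$. Let $\Pi$ be conditional expectation given the colors outside $B_i$, and decompose
$$g=\chi_i(g-\Pi g)+\Pi g+\sum_m\mathbf 1_{E_{i,m}}(g-\Pi g).\tag{8}$$
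Every term has $\mathbb E_i$-mean zero, and $\|\nabla_if\|_{(i)}=\mathbb E_i[gf]$. The first term of (8) contributes
$$\mathbb E_i[\chi_i\,g\,(f-\Pi f)]\le(\mathbb E_i[\chi_i\operatorname{Var}_{B_i}f])^{1/2}.$$

Each remaining term $u$ satisfies $|u|\le C$. Given $\mathcal F_{i-1}$, it depends only on colors in a ball $B(v_i,\rho)$ and has $\|u\|_{(i)}\le\delta$, with the following values.

- For the $m$-th term of the sum, $\rho=CL(m+1)$ and $\delta=C(C\varepsilon)^{w_m/2}$.
- For $\Pi g$, we have $\rho=R+1$ and $\delta=C\eta(R)^{1/2}$. Indeed, Lemma 11 gives $\|\Pi g\|_{(i)}^2=\mathbb E_i[g\,\nabla_i\Pi g]\le C\eta(R)$.

For $j\ge i$, Lemma 11 applied to the stepped half-plane after $v_j$ gives
$$\|\nabla_ju\|_{(i)}\le\min\big\{\delta,\ C\eta\big((d(v_i,v_j)-\rho-1)^+\big)\big\}.$$
Bounding the minimum by the geometric mean shows that the right side, summed over all displacements $v_i-v_j$, is at most $C\rho^2\sqrt\delta$. Also
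$$\mathbb E_i[uf]\le\sum_{j\ge i}\|\nabla_ju\|_{(i)}\|\nabla_jf\|_{(i)}.$$

Sum over the terms of (8) and take $L^2$ norms. We obtain
$$\|\nabla_if\|_2\le(\mathbb E[\chi_i\operatorname{Var}_{B_i}f])^{1/2}+\sum_j\mathsf K(v_i-v_j)\|\nabla_jf\|_2,$$
for a deterministic $\mathsf K\ge0$ with
$$\sum_z\mathsf K(z)\le CR^2\eta(R)^{1/4}+C\sum_{m\ge0}L^2(m+1)^2(C\varepsilon)^{w_m/4}.$$
This is at most $1/2$ for large $R$ and then large $L$. Take the $\ell^2$ norm over $i$, and use Young's inequality to absorb the convolution into the left side. ∎

### 7.3 Canonical paths

Suppose $\chi_i(X)=1$, and let $X'$ be a coloring that agrees with $X$ outside $B_i$. We route $X'$ to $X$ by carrying their charge difference out of the rectangle. Constants may now depend on the fixed parameters.

The index $(0,0)$ is good. A bad cluster through $(m,0)$ has at most $w_m-1\le m$ elements, so it lies in $\{\alpha\ge1\}$. The exterior boundary of a finite diagonally connected cluster, taken with diagonal adjacency, is connected by nearest-neighbor steps [Ti]. Here it consists of good indices.

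We can therefore follow the axis $\beta=0$, detouring around bad clusters, until we reach an index $(m,0)$ with $m\ge s+10$. Its square lies outside $G$. After erasing loops, we have a path of good indices in the region $0\le\alpha\le Cs$, $|\beta|\le C\log(2s)$. Its length is $O(s\log(2s))$. Choose a seed in each of its squares. Consecutive seeds are at distance at least $L/20$, and each lies in the other's square.

The extensions $\widetilde X'$ and $\widetilde X$ differ only in $B(v_i,R+1)$. Their charge difference is $O(R^2)$, so the corresponding particles fit in a ball of radius $r_0$. By Lemma 16, moves lead from $\widetilde X'$ to the coloring $\widetilde X$ with these particles added in the first seed.

Further applications of Lemma 16, always with base coloring $\widetilde X$, transfer the particles from each seed to the next. The last coloring agrees with $X$ on $G$. Restricting all moves to $G$ gives a Glauber path from $X'$ to $X$.

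During each leg, the coloring differs from $X$ only in a bounded neighborhood of the current square. After erasing loops, each leg has bounded length. So the whole path has length $O(s\log(2s))$.

Now fix a move at a vertex $v$ from a coloring $Y$, and consider the triples $(i,X,X')$ whose paths use it.

- The displacement $v_i-v$ lies in a fixed set of size $O(s\log(2s))$.
- The coloring $X$ agrees with $Y$ outside a bounded neighborhood of $v$.
- The coloring $X'$ agrees with $X$ outside $B_i$.

So the move is used $O(s\log(2s))$ times in total. Lemma 18 and Cauchy–Schwarz give
$$\operatorname{Var}f\le\frac{Cs^2\log^2(2s)}{Z(G)}\sum_{\text{moves }Y\to Y'}(f(Y)-f(Y'))^2\le Cns^2\log^2(2s)\,\mathcal E(f),$$
where $\mathcal E$ is the Dirichlet form of Glauber dynamics. This is the upper bound on $t_{\rm rel}$.

The kernel is an average of mixtures of the identity and conditional expectations, so it is positive semidefinite. Hence $t_{\rm mix}(\varepsilon)\le\lceil t_{\rm rel}\log(4^n/\varepsilon)\rceil$.

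### 7.4 The lower bound

For bounded $s$, the test function $\mathbf 1\{X(v)=0\}$ gives $t_{\rm rel}\ge cn$. For large $s$, put
$$\psi(v)=(d(v,V^c)-3)^+,\qquad f=\sum_{v\text{ odd}}\psi(v)\,q_v .$$
A move changes at most four neighboring charges and preserves their sum. Since $\psi$ is Lipschitz, the move changes $f$ by $O(1)$. Thus $\mathcal E(f)\le C$.

Choose $cn$ balls of radius 10 with odd centers, at mutual distance more than 4, on which $\psi\ge s/4$. Given the colors outside the balls, $f$ is a constant plus a sum of independent contributions from the balls.

By Lemma 4, each ball has a filling that is flat within distance 7 of its center. Adding a particle at the center gives a second filling and changes $f$ by at least $s/4$. Both fillings have conditional probability at least $c$. Hence $\operatorname{Var}f\ge cns^2$, and $t_{\rm rel}\ge cns^2$. This completes the proof of Theorem 3. ∎

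## References

[ABCMS] N. Alon, R. Briceño, N. Chandgotia, A. Magazinov, Y. Spinka, *Mixing properties of colorings of the $\mathbb Z^d$ lattice*, arXiv:1903.11685.

[AMMV] D. Achlioptas, M. Molloy, C. Moore, F. Van Bussel, *Sampling grid colorings with fewer colors*, LATIN 2004.

[BD] V. Beffara, H. Duminil-Copin, *The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$*, Probab. Theory Related Fields 153 (2012).

[CL] X. Chen, K. Liu, *An FPRAS for counting common bases of two matroids*, arXiv:2610.06724.

[DRT] H. Duminil-Copin, A. Raoufi, V. Tassion, *Sharp phase transition for the random-cluster and Potts models via decision trees*, Ann. of Math. 189 (2019), arXiv:1705.03104.

[GJMP] L. A. Goldberg, M. Jalsenius, R. Martin, M. Paterson, *Improved mixing bounds for the anti-ferromagnetic Potts model on $\mathbb Z^2$*, LMS J. Comput. Math. 9 (2006).

[GMP] L. A. Goldberg, R. Martin, M. Paterson, *Random sampling of 3-colorings in $\mathbb Z^2$*, Random Structures Algorithms 24 (2004).

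[Gr] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[MOS] F. Martinelli, E. Olivieri, R. Schonmann, *For 2-D lattice spin systems weak mixing implies strong mixing*, Comm. Math. Phys. 165 (1994).

[MS] B. Mohar, J. Salas, *A new Kempe invariant and the (non)-ergodicity of the Wang–Swendsen–Kotecký algorithm*, arXiv:0901.1010.

[MT] F. Martinelli, C. Toninelli, *Towards a universality picture for the relaxation to equilibrium of kinetically constrained models*, Ann. Probab. 47 (2019).

[PR] J. Platnick, D. Randall, *Efficient algorithms for uniformly sampling four- and five-colorings of grid regions*, arXiv:2611.35288.

[Ti] Á. Timár, *Boundary-connectivity via graph theory*, Proc. Amer. Math. Soc. 141 (2013).
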